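\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in, centering]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Mlac}{M_{\mathrm{lac}}}

\begin{document}

\title[Failure of weak type $(1,1)$ estimates]{Failure of weak type $(1,1)$ estimates for maximal averages over curves and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

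\begin{abstract}
We show that the lacunary helical and lacunary spherical maximal operators are not of weak type $(1,1)$ in any dimension $n\ge2$. Consequently, the dyadic averages of an integrable function over a nondegenerate curve, or over a sphere, can diverge almost everywhere. We also show that the maximal function and the Hilbert transform along the moment curve are not of weak type $(1,1)$, and that the $L\log\log L$ estimate of Seeger, Tao and Wright for the parabola is sharp. The main tool is a construction of probability densities whose projections are concentrated in a prescribed set of directions and spread out in the remaining ones.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge 2$ and let $\sigma$ be a finite positive Borel measure on $\R^n$ with compact support. Consider the dilated averages and the lacunary maximal operator
\begin{equation}
A_tf(x):=\int f(x-ty)\,d\sigma(y),\qquad \Mlac f(x):=\sup_{j\in\Z}|A_{2^j}f(x)|.
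\end{equation}
We call $\sigma$ \emph{curved} if it dominates a positive multiple of the surface measure of a $C^2$ submanifold $S$, with $1\le\dim S\le n-1$, whose second fundamental form is nondegenerate at some point and in some normal direction. There are two basic examples. The first is the curve average
\begin{equation}\label{curveavg}
A_tf(x)=\int f(x-t\gamma(s))\chi(s)\,ds,\qquad \det(\gamma'(s),\dots,\gamma^{(n)}(s))\ne0,
\end{equation}
where $\gamma$ is smooth and $\chi\ge0$ is a nonzero bump function. Then $\Mlac$ is the lacunary helical maximal operator. The second is surface measure on $S^{n-1}$, which gives the lacunary spherical maximal operator. More generally, surface measure on any compact $C^2$ submanifold without boundary, of dimension between $1$ and $n-1$, is curved: look at a point farthest from the origin.

Our main result is that none of these operators is of weak type $(1,1)$.

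\begin{theorem}\label{mainthm}
Let $\sigma$ be curved. There is no constant $C$ such that
\begin{equation}\label{weak}
|\{x\in\R^n:\Mlac f(x)>1\}|\le C\|f\|_{L^1(\R^n)}
\end{equation}
for all nonnegative $f\in L^1(\R^n)$.
\end{theorem}

By a standard argument, the corresponding differentiation theorem fails as well.

\begin{theorem}\label{divthm}
Let $\sigma$ be curved. There is a nonnegative $f\in L^1(\R^n)$ such that
\[
\limsup_{j\to\infty}A_{2^{-j}}f(x)=\infty\qquad\text{for almost every }x\in\R^n.
\]
\end{theorem}

For $p>1$, the $L^p$ theory of the two basic examples is now known. When the supremum is taken over all $t>0$, the spherical maximal operator is bounded exactly for $p>n/(n-1)$, by Stein \cite{St76} and Bourgain \cite{Bo}. The helical maximal operator is bounded exactly for $p>n$. This is due to \cite{KLO,BGHS} for $n=3$, to Gan, Maldague and Oh \cite{GMO} for $n=4$ as a consequence of their sharp local smoothing estimates for \eqref{curveavg}, and to Gan, Oh and Shin \cite{GOS} for $n\ge5$. The lacunary operators are bounded for all $p>1$; see Calder\'on \cite{Ca}, Coifman and Weiss \cite{CW}, and \cite{DR}.

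This leaves the behavior of $\Mlac$ on $L^1$, a question which dates from the late 1970s; see \cite{STW03,SeW}. For spheres, Christ \cite{Ch} proved that $\Mlac$ maps $H^1$ to $L^{1,\infty}$. Seeger, Tao and Wright \cite{STW03,STW04} proved a weak type $L\log\log L$ estimate. Cladek and Krause \cite{CK} obtained almost everywhere convergence for functions locally in $L\log\log\log L\,(\log\log\log\log L)^{1+\e}$. Theorems \ref{mainthm} and \ref{divthm} show that these improvements cannot reach $L^1$.

\medskip

We also answer the companion question for a curve passing through the origin. For the moment curve $\gamma_n(s)=(s,s^2,\dots,s^n)$, put
\[
\cM f(x):=\sup_{r>0}\frac1r\int_0^r|f(x-\gamma_n(s))|\,ds,\qquad
\cH f(x):=\mathrm{p.v.}\int_\R f(x-\gamma_n(s))\,\frac{ds}{s}.
\]
These operators are bounded on $L^p$ for $1<p<\infty$; see \cite{NRW,SW}. Near $L^1$, following \cite{CS,Ch}, Seeger, Tao and Wright \cite{STW04} proved for $n=2$ that
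\begin{equation}\label{STW}
|\{\cM f+|\cH f|>\lambda\}|\lesssim\int\frac{|f|}{\lambda}\log\log\Big(e^2+\frac{|f|}{\lambda}\Big).
\end{equation}
The next theorem shows that the double logarithm is necessary, even for indicator functions.

\begin{theorem}\label{parathm}
Let $n\ge2$.
\begin{enumerate}
\item For every sufficiently small $\lambda>0$ there is a bounded set $E\subset\R^n$ of positive measure such that
\[
|\{x:\cM1_E(x)>\lambda\ \text{ and }\ \cH1_E(x)>\lambda\}|\gtrsim_n\frac{\log\log(1/\lambda)}{\lambda}\,|E|.
\]
In particular, neither $\cM$ nor $\cH$ is of weak type $(1,1)$.
\item Let $\Phi:[0,\infty)\to[0,\infty)$ be continuous and nondecreasing, with $\Phi(0)=0$ and $\Phi(t)=o(t\log\log t)$ as $t\to\infty$. There is a nonnegative $f\in L^1(\R^n)$ with $\int\Phi(f)<\infty$ and
\[
\limsup_{r\to0}\frac1r\int_0^rf(x-\gamma_n(s))\,ds=\infty\qquad\text{for almost every }x\in\R^n.
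\]
\end{enumerate}
\end{theorem}

To our knowledge, no counterexample to the weak type $(1,1)$ estimate was known for any of these operators.

\subsection{Main obstacle}

Take $n=2$, and let $f\ge0$ have integral one and very small support. Near the support of $f$, a curve of length $2^j$ is close to a line. So the average of $f$ over that curve is roughly $2^{-j}$ times the value of a projection of $f$. The averages at different scales have disjoint supports, and each has integral comparable to one. To violate the weak type estimate, we must make them comparable to the same height at many scales.

For $\cM$, the arcs $s\sim2^j$ of the parabola have different tangent directions. Hence different scales see different projections, and a Besicovitch set with a variable rate of compression gives Theorem \ref{parathm}.

For circles, all scales see the same projections, and a given value of a projection has the right size for only one scale. If we replace circles by their tangent lines, the weak type estimate becomes true. A counterexample must therefore distinguish between circles which have the same tangent line and different radii.

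\subsection{Ideas of the proof of Theorem \ref{mainthm} for the circle}

Regard $f(x)\,dx\,du$ as a measure on pairs $(x,u)\in\R^2\times S^1$. If $0\le G(x,u)\le f(x)$, then
\[
T_jG(z):=\int G(z-2^ju,u)\,du\le A_{2^j}f(z).
\]
The proof has three steps.

First, suppose we were charged for $\|G\|_1$ in place of $\|f\|_1$. Take $J$ consecutive scales and very fine random sets $\Omega_j\subset\R^2$ of densities $p_j$. Keep the pair $(x,u)$ only if $x+2^ju\in\Omega_j$ for all of these $j$. This keeps a fraction $p=\prod p_j$ of the mass, and
\[
T_jG\approx (p/p_j)\,1_{\Omega_j}\,A_{2^j}f.
\]
We can choose the $p_j$ so that all $J$ heights are comparable to one. The level sets then have total measure about $J\|G\|_1$.

Second, we recover the discarded mass. Replace $f$ by a random cloud of tiny densities. Near $x$, use a density whose projections are spread out in the directions that were kept at $x$, and highly concentrated in the directions that were discarded. By the law of large numbers, the level sets already constructed survive. Because of the concentration, the discarded pairs can be used again at $J$ much larger radii.

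Third, we repeat. Each round uses the same fraction $p$ of the remaining mass, so in the end almost every pair has been used at $J$ scales. The weak type constant is therefore at least a multiple of $J$.

\subsection{Remarks}

The use of Besicovitch sets to disprove an operator bound goes back to Fefferman \cite{Fe}. Our sets are a variant of those of Sawyer \cite{Sa} and Keich \cite{Ke}, and the $L^2$ computation for them is in the spirit of C\'ordoba \cite{Co}. Mattila \cite{Ma} showed that a set can meet almost no lines and yet meet a positive proportion of the curves in another family. His result suggested that circles of different radii could be separated.

Our proof of Theorem \ref{mainthm} is qualitative, and we do not determine the optimal Orlicz class for $\Mlac$. The proof uses that consecutive radii have bounded ratio, so it says nothing about very sparse sequences of radii. In Theorem \ref{parathm}, we claim sharpness only for $n=2$.

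\subsection{Organization of the paper}

Section \ref{secproj} states the result on prescribed projections, Theorem \ref{projthm}. Section \ref{secred} reduces Theorem \ref{mainthm} to the main estimate, Theorem \ref{mainest}, which describes one round of the construction. Section \ref{seckak} contains the planar Kakeya-type estimates, and Section \ref{secprojproof} uses them to prove Theorem \ref{projthm}. Section \ref{secsingle} studies one small density, and Section \ref{secmain} assembles many of them to prove the main estimate. The chain of implications is
\[
\text{Proposition \ref{kak}}\Longrightarrow\text{Theorem \ref{projthm}}\Longrightarrow\text{Proposition \ref{single}}\Longrightarrow\text{Theorem \ref{mainest}}\Longrightarrow\text{Theorem \ref{mainthm}}.
\]
Section \ref{secpara} deduces Theorem \ref{parathm}(1) directly from Proposition \ref{kak}. Section \ref{secdiv} proves the two divergence statements. The only external input is a theorem of Davies, stated in the appendix. It is needed only when $\dim S\ge2$.

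\subsection{Notations}\hfill

\medskip\noindent
$\bullet$ All functions and sets that we construct are Borel, and $|E|$ is the Lebesgue measure of $E$.

\medskip\noindent
$\bullet$ A \emph{density} is a nonnegative function with integral one.

\medskip\noindent
$\bullet$ $f\otimes1_V$ denotes the function $(x,u)\mapsto f(x)1_V(u)$.

\medskip\noindent
$\bullet$ For $t\ge0$ we put $\omega(t):=\min(t,t^2)$. This function is $2$-Lipschitz, and $A\,\omega(t/A)\le\omega(t)$ for $A\ge1$.

\medskip\noindent
$\bullet$ $X\lesssim Y$ means $X\le CY$ for a constant $C$, and $\E$ denotes expectation.

\section{Densities with prescribed projections}\label{secproj}

Let $k\ge1$ and $d=k+1$, and write $y=(y',y_d)\in\R^k\times\R$. For $g\in L^1(\R^d)$ and $\theta\in\R^k$, define
\begin{equation}
P_\theta g(c):=\int_{\R^k}g(y',c+\theta\cdot y')\,dy',\qquad c\in\R.
\end{equation}
Then $\|P_\theta g\|_1\le\|g\|_1$. If $g$ is the density of a random vector $Y$, then $P_\theta g$ is the density of $Y_d-\theta\cdot Y'$.

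A density $h$ on $\R$ is concentrated when $\int\min(h,1)$ is small, and spread out when $\int\omega(h)$ is small. Fix a closed ball $\Theta\subset\R^k$ centered at the origin. For $V\subset\Theta$ and a density $g$ on $\R^d$, put
\begin{equation}
\Err_V(g):=\int_V\int_\R\min(P_\theta g(c),1)\,dc\,d\theta+\int_{\Theta\setminus V}\int_\R\omega(P_\theta g(c))\,dc\,d\theta.
\end{equation}

\begin{theorem}\label{projthm}
For every Borel set $V\subset\Theta$ and every $\e>0$, there is a density $g\in C_c(\R^d)$ with $\Err_V(g)<\e$.
\end{theorem}

\subsection{Comparison to previous work}

Theorem \ref{projthm} is an analogue for measures of Falconer's theorem on sets with prescribed projections \cite{Fa}, which builds on work of Davies \cite{Da}. See \cite{CFMMT} for recent nonlinear versions. For sets, one may take a union of pieces, each of which is visible in only a few directions. This is not enough here, because we need almost all of the mass to be spread out in almost all directions outside $V$.

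\section{Reduction of Theorem \ref{mainthm} to the main estimate}\label{secred}

\subsection{Reduction to a hypersurface}\label{secgraph}

Let $k=\dim S$ and $d=k+1$. After an orthogonal change of coordinates, $S$ contains a graph $\{(u,\phi(u),\psi(u))\}$ over a neighborhood of a point $u_0\in\R^k$. Here $\phi$ is real valued, $\psi$ takes values in $\R^{n-d}$, and $\det D^2\phi(u_0)\ne0$. Moving $u_0$ slightly, we may assume that $u_0\ne0$. Put
\[
\Gamma(u):=(u,\phi(u))\in\R^d,\qquad r_0:=|\Gamma(u_0)|/10,\qquad B:=\{x\in\R^d:|x|<r_0\}.
\]
Fix an open ball $U$ centered at $u_0$, so small that $\nabla\phi$ is a $C^1$ diffeomorphism on a neighborhood of $\overline U$ and $|\Gamma-\Gamma(u_0)|<r_0$ on $U$. For $j\ge0$, the set $B+2^j\Gamma(U)$ lies in $\{8\cdot2^jr_0<|z|<12\cdot2^jr_0\}$. Hence
\begin{equation}\label{disjoint}
\text{the sets }B+2^j\Gamma(U),\ j\ge0,\text{ are pairwise disjoint.}
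\end{equation}

For $F\in L^1(\R^d\times U)$ and $j\ge0$, define
\begin{equation}
T_jF(z):=\int_UF(z-2^j\Gamma(u),u)\,du,\qquad z\in\R^d.
\end{equation}
The operator $T_j$ is positive and commutes with translations of $\R^d$. It satisfies $\|T_jF\|_1\le\|F\|_1$, with equality if $F\ge0$. The condition $z-2^j\Gamma(u)\in B$ confines $u$ to a ball of radius $2^{-j}r_0$, so
\begin{equation}\label{decay}
\|T_j(1_B\otimes1_U)\|_\infty\lesssim2^{-jk}.
\end{equation}

Suppose that \eqref{weak} holds. We claim that there is $W<\infty$ such that
\begin{equation}\label{weakT}
\Big|\Big\{\sup_{j\ge0}T_j(f\otimes1_U)>1\Big\}\Big|\le W\qquad\text{for every density $f$ on $\R^d$.}
\end{equation}
Indeed, fix $j_1$, take $L>2^{j_1}\sup_U|\psi|$, and put $\tilde f(z,z'')=f(z)1_{[-2L,2L]^{n-d}}(z'')$. There is $c>0$, independent of $f$, $j_1$ and $L$, such that
\[
A_{2^j}\tilde f(z,z'')\ge c\,T_j(f\otimes1_U)(z)\qquad\text{for }0\le j\le j_1,\ z''\in[-L,L]^{n-d}.
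\]
Apply \eqref{weak} to $\tilde f/c$ and let $j_1\to\infty$. This gives \eqref{weakT} with $W=2^{n-d}C/c$.

\subsection{The main estimate}

\begin{definition}
A pair $(f,G)$ is \textbf{admissible} if $f$ is a bounded density with compact support in $B$, and $G$ is a function on $\R^d\times U$ with $0\le G\le f\otimes1_U$. We put
\[
\cS(G):=\sum_{j\ge0}|\{T_jG>1\}|,\qquad \cN(G):=|U|-\|G\|_1.
\]
\end{definition}

Thus $\cS(G)$ is the size of the level sets produced by $G$, and $\cN(G)\ge0$ is the mass of $f\otimes1_U$ that $G$ does not use. For an integer $J\ge1$, put
\begin{equation}\label{defp}
p=p(J):=2^{-kJ(J+1)/2}.
\end{equation}

\begin{theorem}[Main estimate]\label{mainest}
Let $(f,G)$ be admissible, $J\ge1$ and $\e>0$. There is a random admissible pair $(f',G')$ such that
\[
\E\,\cS(G')\ge\cS(G)+4^{-k}Jp\,\cN(G)-\e,\qquad \E\,\cN(G')\ge(1-p)\cN(G)-\e.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainthm} assuming Theorem \ref{mainest}]
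Suppose that \eqref{weak} holds. By \eqref{disjoint} and \eqref{weakT}, every admissible pair satisfies $\cS(G)\le W$. Consider the numbers $\kappa\ge0$ such that
\begin{equation}\label{kappa}
\cS(G)+\kappa\,\cN(G)\le W\qquad\text{for all admissible pairs }(f,G).
\end{equation}
They form a closed set containing $0$. Taking $G=0$ shows that $\kappa\le W/|U|$. Let $\kappa$ be the largest such number.

Given an admissible pair, apply \eqref{kappa} to the random pair from Theorem \ref{mainest}. Taking expectations and letting $\e\to0$, we get
\[
\cS(G)+\big(4^{-k}Jp+(1-p)\kappa\big)\cN(G)\le W.
\]
By maximality, $4^{-k}Jp+(1-p)\kappa\le\kappa$. Since $p>0$, this gives $4^{-k}J\le\kappa\le W/|U|$, which is false for large $J$.
\end{proof}

Sections \ref{seckak}--\ref{secmain} are devoted to Theorem \ref{mainest}.

\section{Kakeya-type estimates with variable steps}\label{seckak}

In this section we work in the plane, so that $P_\theta g(c)=\int g(y,c+\theta y)\,dy$ with $\theta\in\R$.

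Let $N\ge2$, and let $a_1<\dots<a_{N+1}$ be real numbers whose increments $\alpha_i:=a_{i+1}-a_i$ are nonincreasing. Write $y=\sum_{l\ge1}e_l(y)2^{-l}$ for the binary expansion of $y\in[0,1)$, terminating when possible. Define
\begin{equation}\label{defg}
\begin{gathered}
\Psi(y):=\sum_{l\ge1}a_{\min(l,N)}\,e_l(y)2^{-l},\qquad \tau:=\alpha_N2^{-N},\\
X:=\{(y,v):0\le y<1,\ 0\le v-\Psi(y)\le\tau\},\qquad g:=\tau^{-1}1_X.
\end{gathered}
\end{equation}
Then $g$ is a density, and $\int g(y,v)\,dv=1$ for $0\le y<1$.

\begin{proposition}\label{kak}
The density $g$ has the following properties.
\begin{enumerate}
\item If $1\le i<N$ and $a_i\le\theta\le a_{i+1}$, then $|\{P_\theta g>0\}|\le3\alpha_i$.
\item Let $I\subset\R$ be a bounded Borel set and put $\Delta_i:=\dist(a_i,I)$. If $\Delta_N>0$, then
\[
\int_I\|P_\theta g\|_2^2\,d\theta\le3\sum_{i=1}^{N-1}\min\Big(1,\frac{\alpha_i}{\Delta_i}\Big)+\frac{6|I|}{\Delta_N}.
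\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $1\le i\le N$, and let $D\subset[0,1)$ be a dyadic interval of length $2^{1-i}$. In the sum
\[
\Psi(y)-a_iy=\sum_{l\ge1}(a_{\min(l,N)}-a_i)e_l(y)2^{-l},
\]
the terms with $l<i$ are constant on $D$, and the term $l=i$ vanishes. The remaining terms are nonnegative, and their sum is at most $\alpha_i\sum_{l>i}(l-i)2^{-l}=2\alpha_i2^{-i}$. Since $\tau\le\alpha_i2^{-i}$, we conclude that
\begin{equation}\label{thin}
\{v-a_iy:(y,v)\in X,\ y\in D\}\ \text{ lies in an interval of length }3\alpha_i2^{-i}.
\end{equation}

If $a_i\le\theta\le a_{i+1}$, it follows that the values of $v-\theta y$ above $D$ lie in an interval of length $5\alpha_i2^{-i}$. There are $2^{i-1}$ intervals $D$, and this proves (1).

For (2), write
\[
\int_I\|P_\theta g\|_2^2\,d\theta=\int_0^1\int_0^1K(y,\tilde y)\,dy\,d\tilde y,\qquad
K(y,\tilde y):=\int_I\int_\R g(y,c+\theta y)g(\tilde y,c+\theta\tilde y)\,dc\,d\theta.
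\]
The substitution $(v,\tilde v)=(c+\theta y,c+\theta\tilde y)$ gives $K\le|y-\tilde y|^{-1}$. Bounding the second factor by $\tau^{-1}$ gives $K\le|I|/\tau$. If $y,\tilde y$ lie in the same dyadic interval of length $2^{1-i}$ and $K(y,\tilde y)\ne0$, then two points of $X$ above them lie on a line with slope in $I$. So \eqref{thin} gives
\begin{equation}\label{close}
\Delta_i|y-\tilde y|\le3\alpha_i2^{-i}.
\end{equation}

Consider first the pairs whose binary expansions first differ at a digit $i<N$. They lie in a dyadic interval of length $2^{1-i}$, on opposite sides of its midpoint. By \eqref{close}, they contribute only if
\[
|y-\tilde y|\le h_i:=3\cdot2^{-i}\min(1,\alpha_i/\Delta_i).
\]
Their total contribution is therefore at most
\[
2^{i-1}\cdot2\iint_{s,t>0,\ s+t\le h_i}\frac{ds\,dt}{s+t}=2^ih_i=3\min(1,\alpha_i/\Delta_i).
\]
The other pairs share their first $N-1$ digits. By \eqref{close} with $i=N$, they contribute only if $|y-\tilde y|\le3\tau/\Delta_N$. Their contribution is at most $(6\tau/\Delta_N)\cdot|I|/\tau$. This proves (2).
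\end{proof}

\section{Proof of Theorem \ref{projthm}}\label{secprojproof}

Call a Borel set $V\subset\Theta$ \emph{selectable} if $\inf_g\Err_V(g)=0$, where $g$ ranges over all densities on $\R^d$. The inner integrals in the definition of $\Err_V$ lie in $[0,1]$ and are $2$-Lipschitz functions of $P_\theta g\in L^1(\R)$. Hence
\begin{equation}\label{lip}
|\Err_V(g)-\Err_V(\tilde g)|\le2|\Theta|\,\|g-\tilde g\|_1,\qquad |\Err_V(g)-\Err_{\tilde V}(g)|\le|V\triangle\tilde V|.
\end{equation}
A \emph{slab} is a set $\{\theta\in\Theta:a\le e\cdot\theta\le b\}$, where $|e|=1$ and $a<b$. We prove three propositions.

\begin{proposition}\label{slab}
Every slab is selectable.
\end{proposition}

\begin{proposition}\label{union}
The union of two selectable sets is selectable.
\end{proposition}

\begin{proposition}\label{approx}
Every Borel subset of $\Theta$ is a limit in measure of finite unions of slabs.
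\end{proposition}

Together with the second inequality in \eqref{lip}, these show that every Borel set is selectable. By the first inequality, we may take $g\in C_c(\R^d)$. So Theorem \ref{projthm} follows from the three propositions.

\subsection{Proof of Proposition \ref{slab}}

Rotating $y'$ and $\theta$ together, we may assume that $V=\{\theta\in\Theta:a\le\theta_1\le b\}$. Fix $\eta>0$ and put
\[
I:=\{\theta_1:\theta\in\Theta,\ \dist(\theta_1,[a,b])\ge\eta\}.
\]
Let $g_N$ be the planar density \eqref{defg} with $a_i=a+(i-1)(b-a)/(N-1)$. Put $\tilde g_N:=N^{-1}g_N(N^{-1/2}\,\cdot)$. This is a density, and $P_s\tilde g_N(c)=N^{-1/2}P_sg_N(N^{-1/2}c)$. By Proposition \ref{kak},
\[
|\{P_s\tilde g_N>0\}|\le\frac{3(b-a)N^{1/2}}{N-1}\quad(a\le s\le b),\qquad
\int_I\|P_s\tilde g_N\|_2^2\,ds\le\frac{3(b-a)+6|I|}{\eta N^{1/2}}.
\]
The set of $\theta\in\Theta$ with $\theta_1\notin[a,b]\cup I$ has measure $O(\eta)$. Since $\omega(t)\le t^2$, for large $N$ we obtain
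\begin{equation}\label{planar}
\int_V\int\min(P_{\theta_1}\tilde g_N,1)\,dc\,d\theta+\int_{\Theta\setminus V}\int\omega(P_{\theta_1}\tilde g_N)\,dc\,d\theta\lesssim_\Theta\eta.
\end{equation}
This finishes the proof if $k=1$.

If $k\ge2$, take $g(y)=\tilde g_N(y_1,y_d)\chi_\delta(y_2,\dots,y_k)$, where $\chi_\delta$ is a density supported in the ball of radius $\delta$ about the origin. Then $P_\theta g$ is an average of translates of $P_{\theta_1}\tilde g_N$ by $O(\delta)$. So $P_\theta g\to P_{\theta_1}\tilde g_N$ in $L^1$ for each $\theta$ as $\delta\to0$. By dominated convergence, $\Err_V(g)$ tends to the left hand side of \eqref{planar}. \qed

\subsection{Proof of Proposition \ref{union}}

We use the following law of large numbers here and in Section \ref{secmain}.

\begin{lemma}\label{lln}
Let $h_1,\dots,h_N$ be independent random nonnegative functions on $\R^m$, all vanishing outside a fixed set $K$ of finite measure. If $\sum_i\E\int\omega(h_i)\le\beta$, then
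\[
\E\Big\|\sum_{i=1}^N(h_i-\E h_i)\Big\|_1\le2\beta+(|K|\beta)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $h_i=b_i+s_i$, where $b_i=h_i1_{\{h_i>1\}}$. Then $b_i\le\omega(h_i)$ and $s_i^2\le\omega(h_i)$. The triangle inequality gives $\E\|\sum(b_i-\E b_i)\|_1\le2\beta$. Independence gives $\E\|\sum(s_i-\E s_i)\|_2^2\le\beta$, and we finish by the Cauchy--Schwarz inequality.
\end{proof}

Let $V_1,V_2$ be selectable and let $\e>0$. Choose a density $g_1\in C_c(\R^d)$ with $\Err_{V_1}(g_1)<\e$. Let $K$ be a bounded interval containing the $1$-neighborhood of
\[
\{y_d-\theta\cdot y':y\in\operatorname{supp}g_1,\ \theta\in\Theta\}.
\]
Choose $0<\e_2\le\e$ with $|K||\Theta|\e_2\le\e^2$, and then a density $g_2\in C_c(\R^d)$ with $\Err_{V_2}(g_2)<\e_2$.

Let $Y_1,\dots,Y_N$ be independent points with density $g_1$, and put
\[
g(y):=\sum_{i=1}^NN^kg_2(N(y-Y_i)).
\]
Each term has integral $1/N$, so $g$ is a density. We have
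\[
P_\theta g(c)=\sum_{i=1}^NP_\theta g_2(N(c-c_i)),
\]
where $c_i=(Y_i)_d-\theta\cdot Y_i'$. Since $t\mapsto\min(t,1)$ is subadditive, $\int\min(P_\theta g,1)\le\int\min(P_\theta g_2,1)$. Hence the directions in $V_2$ contribute at most $\e$ to $\Err_{V_1\cup V_2}(g)$.

For large $N$, all terms of $P_\theta g$ vanish outside $K$. Apply Lemma \ref{lln} with $\beta=\int\omega(P_\theta g_2)$ and integrate in $\theta$. By the Cauchy--Schwarz inequality,
\[
\E\int_{\Theta\setminus V_2}\|P_\theta g-P_\theta\E g\|_1\,d\theta\le2\e_2+(|K||\Theta|\e_2)^{1/2}\le3\e.
\]
Also $\E g=g_1*N^dg_2(N\,\cdot)\to g_1$ in $L^1$. So for large $N$ there is a realization with
\[
\int_{\Theta\setminus V_2}\|P_\theta g-P_\theta g_1\|_1\,d\theta\le4\e.
\]
Outside $V_2$, the sets $V_1\cup V_2$ and $V_1$ agree. Therefore these directions contribute at most $\Err_{V_1}(g_1)+8\e$, and $\Err_{V_1\cup V_2}(g)\le10\e$. \qed

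\subsection{Proof of Proposition \ref{approx}}

For $k=1$, slabs are intervals and the claim is clear. Let $k\ge2$, and let $\mathcal U$ be the class of limits in measure of finite unions of slabs. It is closed under finite unions and under limits in measure.

We show that the intersection of two slabs belongs to $\mathcal U$. This is clear if they are parallel. Otherwise the intersection is $\Theta\cap\Pi^{-1}(Q)$, where $\Pi$ is the orthogonal projection onto the plane spanned by the two normals and $Q$ is a compact parallelogram in that plane. By Theorem \ref{davies}, there is a union of lines $Z\supset Q$ such that $Z\setminus Q$ is null. Given $\e>0$, choose an open set $O\supset Z$ with $|O\setminus Q|<\e$.

Each of these lines is at positive distance from the compact set $\Pi(\Theta)\setminus O$. So it is the axis of a closed strip of positive width which avoids that set. By compactness, finitely many such strips cover $Q$. Their preimages in $\Theta$ are slabs. The union of these slabs contains $\Theta\cap\Pi^{-1}(Q)$ and is contained in $\Theta\cap\Pi^{-1}(O)$, so the excess has measure $O_\Theta(\e)$.

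By the distributive law, $\mathcal U$ is therefore closed under finite intersections. Hence it contains the intersection of $\Theta$ with any finite union of boxes, and so all Borel subsets of $\Theta$. \qed

\section{Estimates for a single small density}\label{secsingle}

We return to the setting of Section \ref{secgraph}. For $\rho>0$, a function $g$ on $\R^d$ and a function $H$ on $\R^d\times U$, put
\[
g^\rho(x):=\rho^{-k}g(x/\rho),\qquad H^\rho(x,u):=\rho^{-k}H(x/\rho,u).
\]
This rescaling multiplies integrals by $\rho$. The goal of this section is the following proposition. Recall $p$ from \eqref{defp}.

\begin{proposition}\label{single}
Let $V\subset U$ be a Borel set, let $J\ge1$ and $j_*\ge0$ be integers, and let $\e>0$. There is a density $g\in C_c(\R^d)$ such that the following holds for all sufficiently small $\rho$.
\begin{enumerate}
\item For $0\le j\le j_*$, we have $\int\omega\big(T_j(g^\rho\otimes1_{U\setminus V})\big)\le\e\rho$.
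\item There is a function $F$ with $0\le F\le g^\rho\otimes1_V$ such that
\[
\|F\|_1\le(p|V|+\e)\rho,\qquad \sum_{j>j_*}|\{T_jF>1\}|\ge(4^{-k}Jp|V|-\e)\rho.
\]
\end{enumerate}
\end{proposition}

\subsection{Approximation by tangent planes}

Define
\[
\zeta_{j,\rho}:U\times\R\to\R^d,\qquad \zeta_{j,\rho}(u,c):=(2^ju,\ 2^j\phi(u)+\rho c).
\]
This map is injective and has constant Jacobian $2^{jk}\rho$. For $H\in L^1(\R^d\times U)$, put
\[
\cP H(u,c):=\int_{\R^k}H\big((y',c+\nabla\phi(u)\cdot y'),u\big)\,dy'.
\]

\begin{lemma}\label{tangent}
Fix $j\ge0$ and a nonnegative $H\in L^1(\R^d\times U)$. As $\rho\to0$,
\[
2^{jk}(T_jH^\rho)\circ\zeta_{j,\rho}\to\cP H\qquad\text{in }L^1(U\times\R),
\]
and the integral of $T_jH^\rho$ outside the range of $\zeta_{j,\rho}$ is $o(\rho)$.
\end{lemma}

\begin{proof}
The maps $H\mapsto2^{jk}(T_jH^\rho)\circ\zeta_{j,\rho}$ and $H\mapsto\cP H$ are linear contractions between $L^1$ spaces. So for the first claim we may assume $H\in C_c(\R^d\times U)$. Put $\delta=2^{-j}\rho$ and write the variable of integration in $T_j$ as $u-\delta y'$. This gives
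\[
2^{jk}T_jH^\rho(\zeta_{j,\rho}(u,c))=\int_{\{y':\,u-\delta y'\in U\}}H\Big(\Big(y',\,c+\frac{\phi(u)-\phi(u-\delta y')}{\delta}\Big),\,u-\delta y'\Big)\,dy'.
\]
These functions converge pointwise to $\cP H$. They are uniformly bounded, and they vanish outside a fixed bounded set because $\phi$ is Lipschitz on $U$. The first claim follows by dominated convergence. The second follows from the first, since $\int T_jH^\rho=\rho\int H=\rho\int\cP H$.
\end{proof}

\subsection{Random cutoffs}

The next lemma is the step that distinguishes different radii.

\begin{lemma}\label{cutoff}
Let $H\ge0$ be a bounded function on $\R^d\times U$ with bounded support. Let $j_1,\dots,j_J\ge0$ be distinct integers, and let $p_1,\dots,p_J\in(0,1]$ have product $p$. Suppose that
\[
E_i\subset\{T_{j_i}H>p_i/p\},\qquad 1\le i\le J.
\]
Then for every $\e>0$ there is a function $F$ with $0\le F\le H$ such that
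\[
\|F\|_1\le p\|H\|_1+\e,\qquad |E_i\cap\{T_{j_i}F>1\}|\ge p_i|E_i|-\e\quad(1\le i\le J).
\]
\end{lemma}

\begin{proof}
The sets $E_i$ are bounded. Put $r_i=2^{j_i}$, and tile $\R^d$ by cubes of diameter $\eta$. Let $\Omega_i$ be a random union of cubes, each cube being included with probability $p_i$. All choices, for all $i$ and all cubes, are independent. Define
\[
F(x,u):=H(x,u)\prod_{l=1}^J1_{\Omega_l}(x+r_l\Gamma(u)).
\]
Then $T_{j_i}F=1_{\Omega_i}Z_i$, where
\[
Z_i(z):=\int_UH(z-r_i\Gamma(u),u)\prod_{l\ne i}1_{\Omega_l}\big(z+(r_l-r_i)\Gamma(u)\big)\,du.
\]
For $z\in E_i$ we have $\E Z_i(z)=(p/p_i)T_{j_i}H(z)>1$. Since $|r_l-r_i|\ge1$ and $|\Gamma(u)-\Gamma(\tilde u)|\ge|u-\tilde u|$, the values of the integrand at $u$ and $\tilde u$ are independent when $|u-\tilde u|>\eta$. Hence $Z_i(z)$ has variance $O(\eta^k)$. By Chebyshev's inequality and dominated convergence,
\[
\E\,|\{z\in E_i:Z_i(z)\le1\}|\to0\qquad\text{as }\eta\to0.
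\]

Next, $|E_i\cap\Omega_i|$ has mean $p_i|E_i|$ and variance $O(\eta^d)$. Finally, $\|F\|_1$ has mean $p\|H\|_1$. For fixed $x,u,\tilde u$, the variables $F(x,u)$ and $F(\tilde x,\tilde u)$ are independent unless $\tilde x$ lies in one of $J$ balls of radius $\eta$. So $\|F\|_1$ also has variance $O(\eta^d)$. Therefore all the required inequalities hold with probability tending to one as $\eta\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{single}}

Put
\[
L:=\frac{J(J+1)}2+1,\qquad p_i:=2^{-ki}\quad(1\le i\le J).
\]
Then $\prod_ip_i=p$ and $2^{kL}=2^k/p$. Choose $\e'>0$ with $J2^{k(j_*+L)}\e'\le\e/2$.

Apply Theorem \ref{projthm} to the set $\nabla\phi(V)$, with a ball $\Theta$ containing $\nabla\phi(U)$. The map $\nabla\phi$ is injective on $U$, and its Jacobian is bounded away from zero. So we obtain a density $g\in C_c(\R^d)$ such that the bounded function $h(u,c):=P_{\nabla\phi(u)}g(c)$ satisfies
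\begin{equation}\label{hsmall}
\int_V\int_\R\min(h,1)\,dc\,du+\int_{U\setminus V}\int_\R\omega(h)\,dc\,du<\e'.
\end{equation}
From now on $g$ is fixed, and $o(1)$ refers to $\rho\to0$.

\medskip

We first prove (1). Apply Lemma \ref{tangent} to $g\otimes1_{U\setminus V}$. Since $\omega$ is Lipschitz and $\omega(t)\le t$, we get
\[
\rho^{-1}\int\omega\big(T_j(g^\rho\otimes1_{U\setminus V})\big)=\int_{U\setminus V}\int_\R2^{jk}\omega(2^{-jk}h)\,dc\,du+o(1)\le\e'+o(1).
\]
Only finitely many $j$ are involved, so (1) follows.

\medskip

To prove (2), we sort the pairs according to the size of $h$. For integers $\ell\ge j_*+L$, put
\[
D_\ell:=\{(u,c)\in V\times\R:2^{k\ell}\le h(u,c)<2^{k(\ell+1)}\},\qquad
H_\ell(y,u):=g(y)\,1_{D_\ell}(u,\,y_d-\nabla\phi(u)\cdot y').
\]
Only finitely many $D_\ell$ are nonempty, and we consider only these. We have $\sum_\ell H_\ell\le g\otimes1_V$ and $\cP H_\ell=h1_{D_\ell}$. Also $\int h(u,c)\,dc=1$ for each $u$, and $t\le A\min(t,1)$ whenever $A\ge1$ and $0\le t\le A$. So \eqref{hsmall} gives
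\begin{equation}\label{most}
\sum_\ell\int_{D_\ell}h\ge|V|-2^{k(j_*+L)}\e'.
\end{equation}

For each $\ell$ we use the $J$ scales
\[
j=j(\ell,i):=\ell-L+i,\qquad1\le i\le J,
\]
all of which exceed $j_*$. Define
\[
E_{\ell,i}:=\zeta_{j,\rho}(D_\ell)\cap\{T_jH_\ell^\rho>p_i/p\}.
\]
On $D_\ell$ we have $2^{-jk}h\ge2^{k(L-i)}=2^kp_i/p\ge2p_i/p$. Hence Lemma \ref{tangent} gives $|E_{\ell,i}|=2^{jk}\rho(|D_\ell|-o(1))$. Since $p_i2^{jk}=4^{-k}p\,2^{k(\ell+1)}$, it follows that
\begin{equation}\label{Esize}
p_i|E_{\ell,i}|\ge\rho\Big(4^{-k}p\int_{D_\ell}h-o(1)\Big).
\end{equation}

For each $\ell$, apply Lemma \ref{cutoff} to $H_\ell^\rho$, the scales $j(\ell,i)$ and the sets $E_{\ell,i}$, with error $\rho^2$. Call the resulting function $F_\ell$, and put $F:=\sum_\ell F_\ell$. Then $0\le F\le g^\rho\otimes1_V$ and $\|F\|_1\le\rho(p|V|+o(1))$.

For fixed $j$, the sets $E_{\ell,i}$ with $j(\ell,i)=j$ have distinct indices $\ell$. They are disjoint because $\zeta_{j,\rho}$ is injective. By \eqref{Esize} and \eqref{most},
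\begin{align*}
\sum_{j>j_*}|\{T_jF>1\}|&\ge\sum_\ell\sum_{i=1}^J|E_{\ell,i}\cap\{T_{j(\ell,i)}F_\ell>1\}|\\
&\ge\rho\Big(4^{-k}Jp\sum_\ell\int_{D_\ell}h-o(1)\Big)\ge\rho\Big(4^{-k}Jp|V|-\frac\e2-o(1)\Big).
\end{align*}
This proves (2). \qed

\section{Proof of Theorem \ref{mainest}}\label{secmain}

We use the following consequence of Chebyshev's inequality. For $h,\tilde h\in L^1(\R^d)$ and $\eta>0$,
\begin{equation}\label{lsc}
|\{\tilde h>1\}|\ge|\{h>1+\eta\}|-\eta^{-1}\|h-\tilde h\|_1.
\end{equation}

\subsection{Reduction to simple pairs}

Call an admissible pair \emph{simple} if it is given by finite sums
\begin{equation}\label{simple}
f=\sum_\nu w_\nu f_\nu,\qquad G=\sum_\nu w_\nu\,f_\nu\otimes1_{U\setminus V_\nu},
\end{equation}
where $w_\nu>0$, $\sum_\nu w_\nu=1$, the $f_\nu$ are densities, and $V_\nu\subset U$. In that case $\cN(G)=\sum_\nu w_\nu|V_\nu|$.

Let $(f,G)$ be any admissible pair, and write $G(x,u)=f(x)q(x,u)$ with $0\le q\le1$. We can approximate $q$ in $L^1(B\times U)$ by functions $\tilde q=\sum_Q1_Q(x)q_Q(u)$, where $\{Q\}$ is a finite partition of $B$ and each $q_Q$ takes values in $\{0,\frac1m,\dots,1\}$ for some $m$. Since
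\[
f\tilde q=\sum_Q\sum_{l=1}^m\frac{f1_Q}{m}\otimes1_{\{q_Q\ge l/m\}},
\]
the pair $(f,f\tilde q)$ is simple. Thus there are simple pairs $(f,G^{(r)})$ with $G^{(r)}\to G$ in $L^1$. Then $\cN(G^{(r)})\to\cN(G)$, and \eqref{lsc} gives $\liminf_r\cS(G^{(r)})\ge\cS(G)$. So we may assume \eqref{simple}.

\subsection{The random pair}

We choose the parameters in the following order. Let $0<\e_0<1$, and put $C_0:=\sum_\nu w_\nu\|f_\nu\|_\infty$. By \eqref{decay}, there is $j_*\ge0$ such that
\begin{equation}\label{jstar}
C_0\,T_j(1_B\otimes1_U)\le\e_0\qquad\text{for all }j>j_*.
\end{equation}
In particular, only the scales $j\le j_*$ contribute to $\cS(G)$. Choose $\eta>0$ such that
\begin{equation}\label{eta}
\sum_{j=0}^{j_*}|\{T_jG>1+\eta\}|\ge\cS(G)-\e_0.
\end{equation}
Put $K:=\bigcup_{j=0}^{j_*}(B+2^j\Gamma(U))$, and choose $0<\e_1\le\e_0$ such that
\begin{equation}\label{epsone}
(j_*+1)\,\eta^{-1}\big(2\e_1+(|K|\e_1)^{1/2}\big)<\e_0.
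\end{equation}
Apply Proposition \ref{single} to each $V_\nu$, with parameters $J,j_*,\e_1$, and call the resulting density $g_\nu$. Finally, let $N$ be a large integer, put $\rho=1/N$, and let $F_\nu$ be the function from Proposition \ref{single}(2).

Take independent samples $(\nu_i,X_i)$, $1\le i\le N$, where $\nu_i=\nu$ with probability $w_\nu$, and $X_i$ has conditional density $f_{\nu_i}$. Define
\begin{gather*}
f'(x):=\sum_{i=1}^Ng_{\nu_i}^\rho(x-X_i),\qquad G':=G_0+G_1,\\
G_0(x,u):=\sum_{i=1}^Ng_{\nu_i}^\rho(x-X_i)1_{U\setminus V_{\nu_i}}(u),\qquad
G_1(x,u):=\sum_{i=1}^NF_{\nu_i}(x-X_i,u).
\end{gather*}
Then $f'$ is a bounded density and $0\le G'\le f'\otimes1_U$. The points $X_i$ lie in the compact set $\operatorname{supp}f\subset B$. So for large $N$ the pair $(f',G')$ is admissible.

The functions $Ng_\nu^\rho=N^dg_\nu(N\,\cdot)$ are approximate identities. Hence
\begin{equation}\label{means}
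\E f'=\sum_\nu w_\nu\,f_\nu*Ng_\nu^\rho\le C_01_B,\qquad
\E G_0=\sum_\nu w_\nu(f_\nu*Ng_\nu^\rho)\otimes1_{U\setminus V_\nu}\to G\ \text{ in }L^1
\end{equation}
as $N\to\infty$. Moreover $\E\|G_0\|_1=\|G\|_1$, and Proposition \ref{single}(2) gives $\E\|G_1\|_1\le p\,\cN(G)+\e_1$. Therefore
\begin{equation}\label{mass}
\E\,\cN(G')\ge(1-p)\cN(G)-\e_0.
\end{equation}

\subsection{The old level sets}

Let $0\le j\le j_*$. The function $T_jG_0$ is a sum of $N$ independent functions vanishing outside $K$, each of which is a translate of some $T_j(g_\nu^\rho\otimes1_{U\setminus V_\nu})$. By Proposition \ref{single}(1), Lemma \ref{lln} applies with $\beta=N\e_1\rho=\e_1$. Together with \eqref{means}, this gives
\[
\E\|T_jG_0-T_jG\|_1\le2\e_1+(|K|\e_1)^{1/2}+o(1)\qquad\text{as }N\to\infty.
\]
By \eqref{lsc}, \eqref{eta} and \eqref{epsone}, for large $N$ we have
\begin{equation}\label{old}
\E\sum_{j=0}^{j_*}|\{T_jG_0>1\}|\ge\cS(G)-2\e_0.
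\end{equation}

\subsection{The new level sets}

Let $j>j_*$ and put $Y_{\nu,j}:=\{T_jF_\nu>1\}$. Then $T_jG_1>1$ on the union of the sets $X_i+Y_{\nu_i,j}$. We show that these sets overlap very little. Let $q_j(z)$ be the probability that $z\in X_1+Y_{\nu_1,j}$. By Markov's inequality, \eqref{means} and \eqref{jstar},
\[
Nq_j(z)\le\E\,T_jG_1(z)\le T_j(\E f'\otimes1_U)(z)\le\e_0.
\]
By independence, $z$ lies in the union with probability
\[
1-(1-q_j(z))^N\ge Nq_j(z)-\tfrac12(Nq_j(z))^2\ge(1-\e_0)Nq_j(z).
\]
We have $\int q_j=\sum_\nu w_\nu|Y_{\nu,j}|$. Integrating in $z$, summing in $j$ and using Proposition \ref{single}(2), we obtain
\begin{equation}\label{new}
\E\sum_{j>j_*}|\{T_jG_1>1\}|\ge(1-\e_0)N\sum_\nu w_\nu\sum_{j>j_*}|Y_{\nu,j}|\ge(1-\e_0)\big(4^{-k}Jp\,\cN(G)-\e_0\big).
\end{equation}

Since $G'\ge G_0$ and $G'\ge G_1$, the expectation $\E\,\cS(G')$ is at least the sum of the left hand sides of \eqref{old} and \eqref{new}. Taking $\e_0$ small enough and recalling \eqref{mass}, we obtain Theorem \ref{mainest}. This completes the proof of Theorem \ref{mainthm}. \qed

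\section{Sharpness of the \texorpdfstring{$L\log\log L$}{L log log L} estimate}\label{secpara}

In this section, we prove Theorem \ref{parathm}(1). Let $N$ be large, and let $g=\tau^{-1}1_X$ be the planar density \eqref{defg} with $a_i=\sqrt i$. The increments $\alpha_i=(\sqrt i+\sqrt{i+1})^{-1}$ are decreasing, and $\tau=\tau_N$ is comparable to $N^{-1/2}2^{-N}$.

Fix a dyadic number $R$ with $N^{1/4}\le R\le N^{1/2}/4$, and put $I=[R,2R]$. We claim that the set
\[
Z_R:=\{(\theta,c)\in I\times\R:P_\theta g(c)>R/6\}
\]
satisfies
\begin{equation}\label{ZR}
|Z_R|\ge1/200.
\end{equation}

Each $\theta\in I$ lies in some $[a_i,a_{i+1}]$ with $i<N$, and then $\alpha_i\le1/\theta\le1/R$. By Proposition \ref{kak}(1), $|\{P_\theta g>0\}|\le3/R$. So the set where $P_\theta g\le R/6$ carries at most half of the mass of $P_\theta g$, and
\[
\iint_{Z_R}P_\theta g(c)\,dc\,d\theta\ge R/2.
\]
For $i>16R^2$ we have $\Delta_i\ge\sqrt i/2$, and hence $\alpha_i/\Delta_i\le1/i$. Also $\Delta_N\ge2R$. By Proposition \ref{kak}(2),
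\[
\int_I\|P_\theta g\|_2^2\,d\theta\le48R^2+3\log N+3\le50R^2.
\]
The Cauchy--Schwarz inequality now gives \eqref{ZR}.

\medskip

We next turn lines into parabolas. Put
\[
E_0:=\{(x_1,x_2):(x_1,x_2+x_1^2)\in X\},\qquad E:=E_0\times[-2N^n,2N^n]^{n-2},
\]
so that $|E|=\tau(4N^n)^{n-2}$. Suppose that $R/2\le x_1\le R$ and $|x_3|,\dots,|x_n|\le N^n$. The function $s\mapsto1_E(x-\gamma_n(s))$ vanishes unless $x_1-1<s\le x_1$. Such $s$ lie in $[1,R]$, so they satisfy $|x_l-s^l|\le2N^n$ for $3\le l\le n$. Substituting $y=x_1-s$, we get
\[
\int_\R1_E(x-\gamma_n(s))\,ds=\int_\R1_X(y,\,x_2-x_1^2+2x_1y)\,dy=\tau P_{2x_1}g(x_2-x_1^2).
\]
If in addition $(2x_1,x_2-x_1^2)\in Z_R$, it follows that
\begin{equation}\label{dyadiclower}
\min\big(\cM1_E(x),\cH1_E(x)\big)\ge\frac1R\int_0^R1_E(x-\gamma_n(s))\,ds>\frac\tau6.
\end{equation}

The map $(x_1,x_2)\mapsto(2x_1,x_2-x_1^2)$ has Jacobian $2$. By \eqref{ZR}, the set of such $x$ has measure at least $(2N^n)^{n-2}/400$. These sets are essentially disjoint for different $R$, and there are $\gtrsim\log N$ values of $R$. So \eqref{dyadiclower} holds, for some dyadic $R$, on a set of measure $\gtrsim_n\tau_N^{-1}(\log N)|E|$.

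Given a small $\lambda$, take the largest $N$ with $\tau_N/6\ge\lambda$. Then $\tau_N$ is comparable to $\lambda$, and $\log N$ is comparable to $\log\log(1/\lambda)$. This proves Theorem \ref{parathm}(1). \qed

\section{Almost everywhere divergence}\label{secdiv}

We pass from the failure of a maximal inequality to divergence by the usual argument with random translates; compare \cite{St61}.

Let $\delta_t$ be either $t\,\mathrm{Id}$ or $\mathrm{diag}(t,t^2,\dots,t^n)$. Let $\mu$ be a finite positive measure on $\R^n$, and put
\[
\cA_jf(x):=\int f(x-\delta_{2^j}y)\,d\mu(y),\qquad j\in\Z.
\]

\begin{lemma}\label{divlem}
Let $\Phi:[0,\infty)\to[0,\infty)$ be continuous and nondecreasing, with $\Phi(0)=0$ and $\Phi(t)\ge t$. Suppose that for every integer $m\ge1$ there is $f_m\ge0$ with
\[
\Big|\Big\{\sup_j\cA_jf_m>m\Big\}\Big|>4^m\int\Phi(f_m).
\]
Then there is $f\ge0$ with $\int\Phi(f)<\infty$ and $\limsup_{j\to\infty}\cA_{-j}f=\infty$ almost everywhere.
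\end{lemma}

\begin{proof}
Write $B_r$ for the ball of radius $r$ about the origin in $\R^n$. There are an integer $j_m$ and a bounded set $E_m$ such that $|E_m|>4^m\int\Phi(f_m)$ and $\sup_{j\le j_m}\cA_jf_m>m$ on $E_m$. We have $\cA_{j-l}(f_m\circ\delta_{2^l})=(\cA_jf_m)\circ\delta_{2^l}$. Replacing $f_m$ by $f_m\circ\delta_{2^l}$ with $l$ large, we may therefore assume that $j_m\le-m$ and $E_m\subset B_1$.

Choose $N_m:=\lceil m|B_{m+1}|/|E_m|\rceil$ independent uniform points $x_{m,i}\in B_{m+1}$. A given point of $B_m$ avoids all the sets $x_{m,i}+E_m$ with probability at most $e^{-m}$. So we can fix the points so that these sets cover $B_m$ up to a set of measure at most $e^{-m}|B_m|$. Put
\[
f(x):=\sup_{m,i}f_m(x-x_{m,i}).
\]
With the convention $\Phi(\infty)=\infty$, we have
\[
\int\Phi(f)\le\sum_mN_m\int\Phi(f_m)\lesssim_n\sum_mm^{n+1}4^{-m}<\infty.
\]
By the Borel--Cantelli lemma, almost every $x$ lies in $\bigcup_i(x_{m,i}+E_m)$ for all large $m$. For such $x$ and $m$ we have $\sup_{j\ge m}\cA_{-j}f(x)>m$.
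\end{proof}

\begin{proof}[Proof of Theorem \ref{divthm}]
Take $\delta_t=t\,\mathrm{Id}$, $\mu=\sigma$ and $\Phi(t)=t$. By Theorem \ref{mainthm} there is $h\ge0$ with $|\{\Mlac h>1\}|>m4^m\|h\|_1$. Apply Lemma \ref{divlem} with $f_m=mh$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parathm}(2)]
Replacing $\Phi(t)$ by $\Phi(t)+t$, we may assume that $\Phi(t)\ge t$. Take $\delta_t=\mathrm{diag}(t,\dots,t^n)$, and let $\mu$ be the image of Lebesgue measure on $[0,1]$ under $\gamma_n$. Then
\[
\cA_jf(x)=2^{-j}\int_0^{2^j}f(x-\gamma_n(s))\,ds.
\]
Let $E$ be the set constructed in Section \ref{secpara} for the level $\lambda$, and put $f_m=(m/\lambda)1_E$. Since $R$ in \eqref{dyadiclower} is dyadic,
\[
\Big|\Big\{\sup_j\cA_jf_m>m\Big\}\Big|\gtrsim_n\lambda^{-1}\log\log(1/\lambda)\,|E|,\qquad \int\Phi(f_m)=\Phi(m/\lambda)\,|E|.
\]
For fixed $m$, we have $\Phi(m/\lambda)=o(\lambda^{-1}\log\log(1/\lambda))$ as $\lambda\to0$. So the hypothesis of Lemma \ref{divlem} holds if $\lambda$ is small enough in terms of $m$.
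\end{proof}

\appendix
\section{A theorem of Davies}

The following result from \cite{Da} was used in the proof of Proposition \ref{approx}, with $Q$ a parallelogram. See \cite{Fa} for generalizations.

\begin{theorem}[Davies]\label{davies}
Let $Q\subset\R^2$ be a measurable set of finite measure. There is a family of lines whose union $Z$ contains $Q$ and satisfies $|Z\setminus Q|=0$.
\end{theorem}

\begin{thebibliography}{CFMMT26}

\bibitem[BGHS25]{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sharp $L^p$ bounds for the helical maximal function}, Amer. J. Math. 147 (2025).

\bibitem[Bou86]{Bo} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986), 69--85.

\bibitem[Cal79]{Ca} C. P. Calder\'on, \emph{Lacunary spherical means}, Illinois J. Math. 23 (1979), 476--484.

\bibitem[CFMMT26]{CFMMT} A. Chang, R. Fraser, A. McDonald, M. Meyer and K. Taylor, \emph{Prescribed projections for a general class of maps and efficient covering by variable plane curves}, arXiv:2609.31602.

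\bibitem[Chr88]{Ch} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. 128 (1988), 19--42.

\bibitem[CS87]{CS} M. Christ and E. M. Stein, \emph{A remark on singular Calder\'on--Zygmund theory}, Proc. Amer. Math. Soc. 99 (1987), 71--75.

\bibitem[CK24]{CK} L. Cladek and B. Krause, \emph{Improved endpoint bounds for the lacunary spherical maximal operator}, Anal. PDE 17 (2024).

\bibitem[CW78]{CW} R. R. Coifman and G. Weiss, \emph{Book review: Littlewood--Paley and multiplier theory}, Bull. Amer. Math. Soc. 84 (1978), 242--250.

\bibitem[C\'or77]{Co} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977), 1--22.

\bibitem[Dav52]{Da} R. O. Davies, \emph{On accessibility of plane sets and differentiation of functions of two real variables}, Proc. Cambridge Philos. Soc. 48 (1952), 215--232.

\bibitem[DR86]{DR} J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal and singular integral operators via Fourier transform estimates}, Invent. Math. 84 (1986), 541--561.

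\bibitem[Fal86]{Fa} K. J. Falconer, \emph{Sets with prescribed projections and Nikodym sets}, Proc. London Math. Soc. (3) 53 (1986), 48--64.

\bibitem[Fef71]{Fe} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971), 330--336.

\bibitem[GMO25]{GMO} S. Gan, D. Maldague and C. Oh, \emph{Sharp local smoothing estimates for curve averages}, arXiv:2507.09696.

\bibitem[GOS26]{GOS} S. Gan, C. Oh and J. Shin, \emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.

\bibitem[Kei99]{Ke} U. Keich, \emph{On $L^p$ bounds for Kakeya's maximal function and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. 31 (1999), 213--221.

\bibitem[KLO22]{KLO} H. Ko, S. Lee and S. Oh, \emph{Maximal estimates for averages over space curves}, Invent. Math. 228 (2022), 991--1035.

\bibitem[Mat86]{Ma} P. Mattila, \emph{Smooth maps, null-sets for integralgeometric measure and analytic capacity}, Ann. of Math. 123 (1986), 303--309.

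\bibitem[NRW76]{NRW} A. Nagel, N. Rivi\`ere and S. Wainger, \emph{A maximal function associated to the curve $(t,t^2)$}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976), 1416--1417.

\bibitem[Saw87]{Sa} E. Sawyer, \emph{Families of plane curves having translates in a set of measure zero}, Mathematika 34 (1987), 69--76.

\bibitem[STW03]{STW03} A. Seeger, T. Tao and J. Wright, \emph{Pointwise convergence of lacunary spherical means}, Contemp. Math. 320 (2003), 341--351.

\bibitem[STW04]{STW04} A. Seeger, T. Tao and J. Wright, \emph{Singular maximal functions and Radon transforms near $L^1$}, Amer. J. Math. 126 (2004), 607--647.

\bibitem[SW11]{SeW} A. Seeger and J. Wright, \emph{Problems on averages and lacunary maximal functions}, Banach Center Publ. 95 (2011), 235--250.

\bibitem[Ste61]{St61} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. 74 (1961), 140--170.

\bibitem[Ste76]{St76} E. M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976), 2174--2175.

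\bibitem[SW78]{SW} E. M. Stein and S. Wainger, \emph{Problems in harmonic analysis related to curvature}, Bull. Amer. Math. Soc. 84 (1978), 1239--1295.

\end{thebibliography}

\end{document}
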